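\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{mainTh}[thm]{Main Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{setup}[thm]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\wU}{\widetilde{U}}
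\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Nil}{\mathbf{Nil}}

\begin{document}

\title[Varieties with a non-resonant automorphism]
{$n$-dimensional projective varieties with one non-resonant automorphism, in any characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal projective variety of dimension $n \ge 3$ over an algebraically closed
field of any characteristic, and let $f$ be an automorphism of $X$ whose dynamical degrees are
non-resonant; for instance, $\lambda_1(f) > \lambda_2(f)$.
We prove that $X$ has an $f$-equivariant birational morphism onto a finite quotient of an abelian variety.
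Every action of $\Z^{\oplus n-1}$ by automorphisms of positive entropy contains such an $f$.
Hence D.-Q.~Zhang's theorem on these actions holds with no assumption on $K_X$,
in every characteristic, and with a single automorphism in place of the group.
\end{abstract}

\maketitle

\section{Introduction}

The base field $k$ is algebraically closed, of arbitrary characteristic.

Let $X$ be a projective variety of dimension $n$, let $N^1(X)$ be the space of $\R$-Cartier divisors
modulo numerical equivalence, and let $H$ be an ample divisor.
The {\it dynamical degrees} and the {\it multipliers} of $f \in \Aut(X)$ are
$$\lambda_j = \lambda_j(f) := \lim_{m \to \infty} \big((f^{m*}H)^j \cdot H^{n-j}\big)^{1/m},
\qquad \mu_j := \lambda_j/\lambda_{j-1} .$$
One has $\mu_1 \cdots \mu_n = 1$, and $\mu_1 \ge \dots \ge \mu_n$ by the Khovanskii--Teissier inequalities.
We say that $f$ has {\it positive entropy} if $\lambda_1 > 1$.
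A closed subset is {\it periodic} under a group if its stabilizer has finite index.

Dinh and Sibony \cite{DS} bounded by $n-1$ the rank of a commutative group of automorphisms of positive entropy.
The extremal case is described by the following hypothesis of \cite{Zh}.

\begin{itemize}
\item[{\bf Hyp(A)}]
{\it The image of $G \le \Aut(X)$ in $\mathrm{GL}(N^1(X))$ is isomorphic to $\Z^{\oplus n-1}$,
and all its non-trivial elements have positive entropy.}
\end{itemize}

For $k = \C$ and $n \ge 3$, Zhang \cite[Main Theorem 2.5]{Zh} proved that such an $X$ is equivariantly
birational to a torus quotient, \'etale in codimension one, exactly when some equivariant model carries a periodic
klt boundary $D$ with $K_X + D$ pseudo-effective. This criterion is met if $X$ is not rationally connected.

We remove the condition on $K_X + D$ and the restriction on the characteristic, and we lower the
rank from $n-1$ to $1$. The general statement is Main Theorem \ref{Main}. Here are its principal cases.

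\begin{theorem}\label{ThA}
Let $X$ be a normal projective variety of dimension $n \ge 3$ over $k$, and let $G \le \Aut(X)$.
Suppose that one of the following holds.
\begin{itemize}
\item[(i)] $X$ and $G$ satisfy Hyp(A).
\item[(ii)] $G = \langle f \rangle$ and $\lambda_1(f) > \lambda_2(f)$.
\item[(iii)] $G = \langle f \rangle$ and $\mu_{i_1} \cdots \mu_{i_d} \ne 1$
whenever $1 \le d \le n-2$ and $i_1 \le \dots \le i_d$.
\end{itemize}
Then there are an abelian variety $T$ and a finite group $F$, acting on $T$ freely off a finite set,
with the following properties.
\begin{itemize}
\item[(1)] There is a birational morphism $c : X \to Y := T/F$, and $|F| K_Y \sim 0$.
\item[(2)] The action of $G$ descends to $Y$, and lifts to an action on $T$ of a group
$\widetilde{G}$ with $\widetilde{G}/F \cong G$.
\item[(3)] The exceptional locus of $c$ is the union of the positive-dimensional $G$-periodic proper
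subvarieties of $X$, and its image in $Y$ is finite.
\end{itemize}
\end{theorem}

\begin{remark}
(1) By case (i), the two equivalent conditions of \cite[Main Theorem 2.5]{Zh} always hold,
also for rationally connected $X$. No subgroup of finite index is needed.

(2) For $n = 3$, Condition (iii) says $\lambda_1 \ne \lambda_2$.
For $n = 3$ and $n = 4$ it is equivalent to
\begin{equation}\label{pairs}
\mu_i \mu_j \ne 1 \quad (1 \le i \le j \le n).
\end{equation}
Example \ref{ex} shows that neither the case $i = j$ nor the case $i < j$ can be left out of (\ref{pairs}).
\end{remark}

For $n \ge 5$ our hypothesis is stronger than (\ref{pairs}), and we do {\it not} prove the following.

\begin{conjecture}
If $f \in \Aut(X)$ satisfies (\ref{pairs}), then $X$ is $f$-equivariantly birational to
a finite quotient of an abelian variety.
\end{conjecture}

\begin{example}\label{ex}
(1) Let $E$ be an elliptic curve, and let $f \in \mathrm{GL}_n(\Z)$ be the companion matrix of a Pisot unit of degree $n$.
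On $E^n$ the multipliers of $f$ are the squared moduli of its eigenvalues, so $\lambda_1 > \lambda_2$.
It descends to $E^n/F$ for every $F \le \Aut(E, 0)$ acting diagonally.
For $E$ supersingular in characteristic $2$, this gives a wild quotient by a non-abelian group of order $24$.

(2) Let $C$ be a curve of genus $2$. On $E^n \times C$ the map $f \times \mathrm{id}$ has $\lambda_1 = \lambda_2 > 1$,
and (\ref{pairs}) fails only for $i = j = 2$. No abelian variety dominates $E^n \times C$.

(3) Let $S$ be a complex K3 surface without $(-2)$-curves, and $g \in \Aut(S)$ of positive entropy.
The multipliers of $g$ and of $g \times g$ differ from $1$. Yet $S$ and $S \times S$ are simply connected and have
no birational contraction, so Theorem \ref{ThA}\,(1) fails for both. In particular $n \ge 3$ is necessary.
\end{example}

\begin{setup} {\bf Related works.}
The closest result is \cite{Zh}. Over $\C$, it was followed by work on periodic subvarieties \cite{HTZ},
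on rank $n-2$ \cite{HL}, and on K\"ahler threefolds \cite{Zho}.
Hu \cite{Hu} extended the bound on the rank to all characteristics,
and studied the extremal case when the Albanese variety is non-zero.

Our proof passes through varieties over $\Fp$ whose tangent bundle becomes trivial on a finite cover.
Smooth projective varieties of this kind are quotients of abelian varieties if they are ordinary or Frobenius split,
by Mehta--Srinivas \cite{MS} and Ejiri--Yoshikawa \cite{EY}.
We can assume neither smoothness nor Frobenius splitting, and use the automorphism instead.
\end{setup}

\begin{setup} {\bf The four ingredients of the proof.}
The work is done over $\Fp$ and then lifted. The minimal model program and Yau's theorem are not used.

(1) Non-resonance forces zero entropy on periodic subvarieties. Keel's theorem \cite{Keel} then contracts them to points.

(2) Langer's Bogomolov inequality \cite{La}, applied along a flag of eigenclasses, shows that
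a Frobenius pullback of the tangent bundle is trivial on a finite \'etale cover of the smooth locus.

(3) The infinitesimal automorphisms of the perfected universal cover form a group contracted by Frobenius.
We adapt to it an argument of Gl\"ockner and Willis \cite{GW} for locally compact groups, and obtain a formal Lie group.

(4) The monodromy of this formal group is controlled by the theory of companions, following an idea of Koshikawa \cite{Ko}.
This step (Lemma \ref{mono}) uses the existence of crystalline companions, for which the reference is Kedlaya's preprint \cite{Ke2}.
\end{setup}

\section{More general results for non-resonant automorphisms}

A {\it resonance} of $f$ is a sequence $\alpha_1 \ge \dots \ge \alpha_d$ of multipliers, repetitions allowed,
such that $1 \le d \le n-2$ and
$$\alpha_1 \cdots \alpha_d = 1, \qquad
\alpha_1 \cdots \alpha_j \le \min(\lambda_j, \lambda_{n-d+j}) \quad (1 \le j \le d).$$

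\begin{itemize}
\item[{\bf Hyp(NR)}]
{\it $n = \dim X \ge 3$, and $f \in \Aut(X)$ has no resonance.}
\end{itemize}

\begin{remark}\label{conv}
(1) Any nef and big class $A$ may replace $H$ in the definition of $\lambda_j$: for $a \gg 0$ both $aA - H$
and $aH - A$ are pseudo-effective, and one exchanges the factors one at a time.
So Hyp(NR) is invariant under equivariant generically finite surjective morphisms. It is also invariant under iteration.

(2) We often use Birkhoff's Perron--Frobenius theorem. If a linear automorphism preserves a closed convex cone which spans
the space and contains no line, then the cone contains an eigenvector for the spectral radius.
\end{remark}

\begin{proposition}\label{PropA}
Let $n \ge 3$.
\begin{itemize}
\item[(1)] Each of Conditions (ii) and (iii) of Theorem \ref{ThA} implies Hyp(NR).
\item[(2)] Under Hyp(A), some $f \in G$ has $\lambda_1(f) > \lambda_2(f)$.
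\end{itemize}
\end{proposition}

\begin{proof}
(1) This is clear for (iii). Under (ii) we have $\mu_1 > 1 > \mu_2$. A resonance would thus begin with
$\alpha_1 = \lambda_1$, whereas $\alpha_1 \le \lambda_{n-d+1} \le \lambda_2$.

(2) We repeat the argument of \cite{DS}. Let $G^*$ be the image of $G$. Let $\Xi$ be the finite set of homomorphisms
$\xi : G^* \to \R$ for which some nef class $L \ne 0$ satisfies $g^*L = e^{\xi(g)}L$ for all $g$.
By Perron--Frobenius and commutativity, $\log \lambda_1(g) = \max_{\Xi} \xi(g)$.
For $g \ne 1$ these values are bounded away from $0$, as $g^*$ is an integer matrix of fixed size.
Every ray in $G^* \otimes \R$ comes arbitrarily close to non-zero lattice points. So $\max_{\Xi} \xi > 0$ off the origin.
Hence $\Xi$ spans the dual space and $|\Xi| \ge n$.

A product of $j \le n$ such classes with distinct characters has positive degree.
Otherwise take a shortest counterexample $\Theta L L'$, with $\Theta$ a product of $j-2$ of them.
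For ample $x_i$, the Hodge index theorem makes $L$ and $L'$ proportional modulo the kernel of the bilinear form
given by $\Theta x_1 \cdots x_{n-j}$. So the ratio of $\Theta L x_1 \cdots x_{n-j+1}$ to $\Theta L' x_1 \cdots x_{n-j+1}$
does not depend on the last ample class. By symmetry it is constant, and $L$, $L'$ have the same character.

It follows that any $n$ distinct elements of $\Xi$ add up to zero. Hence $\Xi = \{\xi_1, \dots, \xi_n\}$,
and $\sum \xi_i = 0$ is the only relation. Among the monomials of degree $n$ in the corresponding classes $L_i$,
only $L_1 \cdots L_n$ is non-zero. Computing with $A = \sum L_i$, we see that the multipliers of $g$ are the $e^{\xi_i(g)}$.
Choose $f$ with $\xi_i(f) < 0$ for all $i \ge 2$.
\end{proof}

The geometric core of the paper is the next theorem. We write $\Fr$ for the absolute Frobenius.

\begin{theorem}\label{ThB}
Let $Y$ be a normal projective variety of dimension $n \ge 3$ over $\Fp$, with smooth locus $U$, and let $f \in \Aut(Y)$. Suppose that
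\begin{itemize}
\item[(a)] $Y$ has no positive-dimensional $f$-periodic proper subvariety, and
\item[(b)] for some $e$, the pullback $\Fr^{e*}\cT_U$ of the tangent bundle is trivial on a finite \'etale cover of $U$.
\end{itemize}
Then there is a finite Galois cover $T \to Y$, \'etale over $U$, such that $T$ is an abelian variety
and an iterate of $f$ lifts to $T$.
\end{theorem}

\begin{mainTh}\label{Main}
Let $X$ be a normal projective variety over $k$, and let $f$ satisfy Hyp(NR).
Let $G \le \Aut(X)$ contain $f$, and assume that $g^*$ and $f^*$ commute on $N^1(X)$ for all $g \in G$.
Then all the conclusions of Theorem \ref{ThA} hold.
\end{mainTh}

Theorem \ref{ThA} follows from Main Theorem \ref{Main} and Proposition \ref{PropA}.

\section{Preliminary results}

\begin{setup}\label{not}
In this section $X$ is a projective variety of dimension $n$ and $f \in \Aut(X)$.
Put $N := N^1(X)$ and $H_m := f^{m*}H$ for $m \in \Z$.
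Let $V \subseteq N$ be the sum of the generalized eigenspaces of $f^*$ for the eigenvalues of modulus $\ne 1$.

Let $N^j$ be the span of the products of $j$ classes of $N$, modulo those of degree zero on all $j$-dimensional subvarieties.
Each subvariety is a component of a complete intersection of multiples of $H$. So the norm of a product $\Theta \in N^j$
of nef classes is comparable to $\Theta \cdot H^{n-j}$. Consequently
\begin{equation}\label{spec}
\text{the eigenvalues of $f^*$ on $N^j$ have modulus in } [\lambda_{n-j}^{-1}, \lambda_j].
\end{equation}
We use Siu's criterion, whose proof \cite[Theorem 2.2.15]{Laz} works in any characteristic:
if $A, B$ are nef and $A^n > nA^{n-1}B$, then $A - B$ is big.
\end{setup}

The first lemma is a form of Xie's recursive inequalities \cite{Xie}.

\begin{lemma}\label{big}
If $\alpha > 0$ is not a multiplier, there is $\rho > 1$ such that
$\alpha^{-m}H_m + \alpha^m H_{-m} - \rho^m H$ is big for $m \gg 0$.
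If $1$ is not a multiplier, then $V$ contains a big class.
\end{lemma}

\begin{proof}
Put $M := \alpha^{-m}H_m + \alpha^m H_{-m}$ and $a_j := \lambda_j \alpha^{n/2 - j}$.
Expand, and bound $H \cdot H_m^j \cdot H_{-m}^{n-1-j}$ by the product of the norms. This gives
$$M^n \ge e^{o(m)} \max_j a_j^{2m}, \qquad M^{n-1} H \le e^{o(m)} \max_j (a_j a_{j+1})^m .$$
As $a_{j+1}/a_j = \mu_{j+1}/\alpha \ne 1$, we have $\max a_j a_{j+1} < \max a_j^2$. Now apply Siu's criterion.
For $\alpha = 1$, the component of $M$ in the invariant complement of $V$ grows polynomially.
So the component in $V$ is big for $m \gg 0$.
\end{proof}

The next lemma is an algebraic substitute for Demailly's regularization of currents.

\begin{lemma}\label{jets}
For an effective Cartier divisor $D$ there is $b$ such that $g^*D + bH$ is nef for all $g \in \Aut(X)$.
\end{lemma}

\begin{proof}
For a coherent sheaf $\mathcal{P}$ and a curve $C \subset X$, let $\mathcal{P}_C$ be the pullback to the normalization
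of $C$, modulo torsion. There is $b$, independent of $C$, such that invertible subsheaves of $\mathcal{P}_C$ have degree $\le bH \cdot C$.
Indeed, on any subvariety $S$ there is a map $\mathcal{P}|_S \to \OO_S(bH)^{\oplus r}$ which is a subbundle inclusion over a dense open set.
This settles the curves in $S$ meeting that set, and we conclude by noetherian induction.

Let $\mathcal{P}^j$ and $\mathcal{P}^j(D)$ be the sheaves of principal parts of order $j$ of $\OO_X$ and $\OO_X(D)$.
The locus where the $j$-jet of the equation of $D$ vanishes is constructible, and these loci decrease to the empty set.
So the $r$-jet vanishes nowhere for some $r$. The same $r$ works for every $g^*D$.

Given $C$, take the least $j \le r$ for which the $j$-jet is non-zero in $\mathcal{P}^j(D)_C$.
It lies in the kernel of $\mathcal{P}^j(D)_C \to \mathcal{P}^{j-1}(D)_C$. The ideal of the diagonal kills this kernel,
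which is therefore $\ker(\mathcal{P}^j_C \to \mathcal{P}^{j-1}_C) \otimes \OO(D)$.
Thus $\OO(-D)_C$ embeds in $\mathcal{P}^j_C$. Hence $-D \cdot C \le bH \cdot C$, with $b$ depending only on $r$.
\end{proof}

Call $\alpha > 0$ a {\it weight} if $\gamma \circ f^* = \alpha \gamma$ for some linear form $\gamma \ne 0$ on $N$
which is non-negative on ample classes.

\begin{lemma}\label{weight}
Every weight $\alpha \ne 1$ is a multiplier.
\end{lemma}

\begin{proof}
For $D$ effective Cartier, Lemma \ref{jets} gives $\alpha^m \gamma(D) + b\gamma(H) \ge 0$ for all $m \in \Z$.
So $\gamma(D) \ge 0$, and $\gamma$ is positive on big classes.
But its value on the class in Lemma \ref{big} would be $(2 - \rho^m)\gamma(H) < 0$.
\end{proof}

\begin{setup}\label{lead} {\bf Leading classes.}
This is a variant of the quasi-nef sequences of \cite{Z-Tits}.
Let $N'\ne 0$ be an $f^*$-equivariant quotient of $N$ in which the closure $\mathcal{K}$ of the image of the ample cone contains no line.
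Let $\alpha$ be the spectral radius of $f^*$ on $N'$. By Perron--Frobenius for the dual cone, $\alpha$ is a weight.
By Perron--Frobenius for $\mathcal{K}$, some generalized eigenvector $L \in N$ for $\alpha$ maps to a non-zero eigenvector in $\mathcal{K}$.
We call $L$ a {\it leading class} of $N'$.

A {\it positive eigenform} is a non-zero symmetric multilinear form $\omega$ on $N$ which is non-negative on ample classes
and is multiplied by a scalar under $f^*$. If its degree is positive, the above applies to $N/\ker \omega$,
where $\ker \omega := \{x \mid \omega(x, \cdot) = 0\}$. For a leading class $L$, the form $\omega(L, \cdot)$ is again a positive eigenform.
\end{setup}

\begin{lemma}\label{short}
Assume Hyp(NR). Let $W$ be an $f$-invariant real cycle class of dimension $d$.
Let $L_1, \dots, L_d \in N$ be generalized eigenvectors whose eigenvalues $\alpha_i$ are weights, with $L_1 \cdots L_d \cdot W \ne 0$.
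Then $\prod \alpha_i = 1$, and the number $e$ of indices with $\alpha_i \ne 1$ is $0$ or at least $n-1$.
\end{lemma}

\begin{proof}
Each partial product of the $L_i$ is a non-zero generalized eigenvector. As $W$ is invariant, $\prod \alpha_i = 1$.
Reorder so that $\alpha_1 \ge \dots \ge \alpha_e$ are those different from $1$. They are multipliers by Lemma \ref{weight}.
Applying (\ref{spec}) to $L_1 \cdots L_j$ and $L_{j+1} \cdots L_e$ gives
$\alpha_1 \cdots \alpha_j \le \min(\lambda_j, \lambda_{n-e+j})$. For $1 \le e \le n-2$ this would be a resonance.
\end{proof}

\begin{lemma}\label{dich}
Assume Hyp(NR), and let $W \subseteq X$ be a periodic subvariety of dimension $d \ge 1$.
Either $V$ is numerically trivial on $W$, or $d \ge n-1$ and some class in $V$ is big on $W$.
\end{lemma}

\begin{proof}
For $W = X$ use Lemma \ref{big}. Let $d \le n-1$. Iterating $f$, assume that $W$ is invariant.
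Its intersection form $\omega_0$ is a positive eigenform, whose kernel consists of the classes numerically trivial on $W$.
Choose successively a leading class $L_j$ of $N/\ker \omega_{j-1}$, and put $\omega_j := \omega_{j-1}(L_j, \cdot)$.
The eigenvalues $\alpha_j$ are non-increasing.
If $d \le n-2$, or if some $\alpha_j = 1$, then $\alpha_1 = 1$ by Lemma \ref{short}.
Since $f^*$ preserves a lattice in $N/\ker \omega_0$, all its eigenvalues there have modulus $1$, and $V \subseteq \ker \omega_0$.

Suppose that both alternatives fail. By Hahn--Banach and Perron--Frobenius on $V^{\perp}$, there is an $f^*$-invariant linear form $\gamma$
which is positive on all classes big on $W$. By the above, every choice of the $L_j$ gives $\alpha_r > 1 > \alpha_{r+1}$ for some $r$.
We make the choice as follows. Take $L_{j+1} = L_j$ whenever $\omega_j(L_j, \cdot) \ne 0$.
Otherwise, as long as the spectral radius exceeds $1$, take $L_{j+1}$ leading for $N/(\ker \omega_j \cap \ker \gamma)$.
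Then $\gamma(L_{j+1}) = 0$, so it is also leading for $N/\ker \omega_j$.

Consider the assertion $(S_j)$: there are ample classes $A$ for which both
$$\gamma(A) \quad \text{and} \quad \omega_j(A^{d-j-1}, H)/\omega_j(A^{d-j})$$
are arbitrarily small. In $N/\ker \omega_r$ we have $H_m \to 0$ as $m \to +\infty$.
So for $\delta > 0$ and $m \gg 0$, the class $\delta H - H_m$ maps into $\mathcal{K}$, and so does $\delta H_{-m} - H$.
Thus $A = \sqrt{\delta} H_{-m}$ proves $(S_r)$.

Suppose $(S_j)$ holds and $L := L_{i+1} = \dots = L_j$ is a maximal block of equal classes, with $j \le r$. Then $\omega_j(L, \cdot) = 0$.
Comparing the coefficients of $t^{j-i}$, the ratio for $\omega_i$ and $A + tL$ tends, as $t \to \infty$, to at most the ratio for $\omega_j$ and $A$.
Also $\gamma(A + tL) = \gamma(A)$, and $tL$ is a limit of ample classes modulo $\ker \omega_i \cap \ker \gamma$. So $(S_i)$ holds.

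We arrive at $(S_0)$. By Siu's criterion $A - H$ is then big on $W$. So $0 < \gamma(H) < \gamma(A)$ with $\gamma(A)$ arbitrarily small, which is absurd.
\end{proof}

\begin{proposition}\label{nef}
Assume Hyp(NR). There are an $f$-invariant closed subset $Z \ne X$ without isolated points and a class $A \in V$
such that $V$ is numerically trivial on $Z$, and $A \cdot C \ge H \cdot C$ for every curve $C \not\subset Z$.
\end{proposition}

\begin{proof}
Let $\|C\|$ be the norm of a curve $C$ as a linear form on $V$.
We claim that each periodic closed subset $B$ has a closed subset $Z_B$ on which $V$ is numerically trivial,
such that $H \cdot C = O(\|C\|)$ for the curves $C \subseteq B$ not in $Z_B$.

We use noetherian induction, and may assume that $B$ is irreducible and invariant. If $V$ is trivial on $B$, take $Z_B = B$.
Otherwise Lemma \ref{dich} gives $x \in V$ with $x|_B \equiv H + D$ and $D$ effective.
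The invariant set $B' := \bigcap_{m \in \Z} f^m(\Supp D)$ is a finite intersection.
So a curve $C \subseteq B$ not in $B'$ is moved out of $\Supp D$ by some $f^m$ with $|m|$ bounded.
Then $H \cdot f^m(C) \le x \cdot f^m(C)$, and we can take $Z_B = Z_{B'}$.

Let $Z$ be $Z_X$ without its isolated points. It is the union of the curves with $\|C\| = 0$, so it is invariant.
Take $x \in V$ with $x \equiv H + D$, where $D$ is a non-negative combination of effective Cartier divisors. In particular $Z \ne X$.
By Lemma \ref{jets}, $A := f^{m*}x + f^{-m*}x$ satisfies
$$A \cdot C \ge H \cdot f^m(C) + H \cdot f^{-m}(C) - 2bH \cdot C$$
with $b$ independent of $m$. As $f^*|_V$ has no eigenvalue of modulus $1$, we have
$\|f^m(C)\| + \|f^{-m}(C)\| \ge b_m \|C\|$ with $b_m \to \infty$.
Since $\|C\| = O(H \cdot C)$ for all curves, a large $m$ will do.
\end{proof}

\begin{proposition}\label{flat}
Assume Hyp(NR), with $X$ normal and $k = \Fp$. There is an $f$-equivariant birational morphism $X \to Y$,
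contracting exactly the curves in $Z$, such that $Y$ and $f$ satisfy the hypotheses of Theorem \ref{ThB}.
\end{proposition}

\begin{proof}
{\it Step 1: the contraction.}
The classes numerically trivial on $Z$ form a rational subspace containing $A$.
A rational class $A'$ in it, close to $A$, has $A' \cdot C \ge \frac12 H \cdot C$ for $C \not\subset Z$.
So $A'$ is nef, and big on every subvariety not contained in $Z$. Over $\Fp$, its restriction to $Z$ is torsion.
By \cite[Theorem 0.2]{Keel}, a nef line bundle in characteristic $p$ is semi-ample if it is so on the reduced union of the subvarieties
on which it is not big. Hence all such $A'$ are semi-ample.

They define the same contraction onto a normal variety $Y$, and $f$ descends to $Y$.
Being a convex combination of them, $A$ comes from an ample class on $Y$, which lies in the space $V$ of $Y$.
So $1$ is not a weight on $Y$, and by Lemma \ref{dich} no periodic subvariety of $Y$ has dimension in $[1, n-2]$.
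In particular the smooth locus $U$ has finite complement.
From now on we work on $Y$, and ample classes are rational. Sheaves on $U$ have classes $c_1$ and $\ch_2$ in the rational Chow groups of $Y$, as $n \ge 3$.

\medskip
{\it Step 2: a measure of instability.}
Let $E$ be a torsion-free sheaf on $U$. Take an increasing filtration of some $\Fr^{e*}E$ with torsion-free quotients $E_i$ of ranks $r_i$,
and reals $w_1 \ge w_2 \ge \cdots$ with $\sum r_i w_i^2 \le 1$. Put $\zeta := p^{-e} \sum w_i c_1(E_i)$.
For a product $\gamma$ of $n-1$ ample classes, let $h_E(\gamma) := \sup \zeta \cdot \gamma$ over all these choices.
The function $h_E$ is non-negative, homogeneous and subadditive. Embedding $E$ in some $\OO(bH)^{\oplus r}$ shows that $h_E(\gamma) = O(H \cdot \gamma)$.

Let $\Sigma$ be a product of $n-2$ ample classes and let $y$ be ample. We claim that some $\zeta$ as above satisfies
\begin{equation}\label{bog}
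\Sigma y \zeta = h_E(\Sigma y), \qquad
2 \ch_2(E) \Sigma \le \Sigma \zeta^2 \le h_E(\Sigma y)^2/\Sigma y^2 .
\end{equation}
By \cite[Theorems 2.7 and 3.2]{La}, for $e \gg 0$ the Harder--Narasimhan quotients $E_i$ of $\Fr^{e*}E$ for $\Sigma y$ are strongly semistable,
and $2r_i \ch_2(E_i)\Sigma \le c_1(E_i)^2 \Sigma$.
(These results concern nef polarizations on smooth varieties. Apply them on a smooth Galois alteration of $Y$;
by uniqueness, the filtration descends after a Frobenius pullback.)

Put $\xi_i := c_1(E_i)/(r_i p^e)$, $s_i := \Sigma y \xi_i$ and $s^2 := \sum r_i s_i^2$ with $s \ge 0$.
Take $w_i = s_i/s$, or $w_i = 0$ if $s = 0$. Then $\Sigma y \zeta = s$.
This is the supremum, by the maximality of the Harder--Narasimhan polygon, Abel summation and Cauchy--Schwarz.
By the Hodge index theorem, the form given by $\Sigma$ is $-|\cdot|^2$ on $y^{\perp}$ for a Euclidean seminorm. Hence
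$$2\ch_2(E)\Sigma \le \frac{s^2}{\Sigma y^2} - \sum r_i |\xi_i^{\perp}|^2
\le \frac{s^2}{\Sigma y^2} - |\zeta^{\perp}|^2 = \Sigma \zeta^2 ,$$
again by Cauchy--Schwarz. This proves (\ref{bog}).

\begin{claim}\label{van}
If $E$ is a vector bundle on $U$ with $f^*E \cong E$, then $h_E = 0$, and $\ch_2(E) \Sigma = 0$ for all $\Sigma$.
\end{claim}

Write $h = h_E$; it is $f$-invariant. Put $\Theta_0 := 1$ and $\Theta_{j+1} := \Theta_j L_{j+1} \in N^{j+1}$,
where $L_{j+1}$ is a leading class of $N/\{x \mid \Theta_j x = 0\}$. Its eigenvalue $\alpha_{j+1}$ is not $1$, by Step 1.
Each $\Theta_j$ is a non-zero eigenvector. It is the limit of a sequence $(\Theta^{\nu})$ of positive multiples of products of $j$ ample classes.
Call any such sequence an {\it approximation}. We prove by descending induction on $j \le n-1$:
\begin{itemize}
\item[$(*_j)$] $h(\Theta^{\nu} x_1 \cdots x_{n-1-j}) \to 0$ for all approximations of $\Theta_j$ and all ample $x_i$.
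\end{itemize}

Passing to subsequences, we only consider approximations for which all these countably many sequences converge.
It is enough to show that the limit is $a\, \Theta_{j+1} x_1 \cdots x_{n-1-j}$ with $a$ independent of the $x_i$.
Indeed, the constants $a$ which arise are bounded. Applying $f^*$ or its inverse to an approximation, and rescaling, multiplies $a$ by $\alpha_{j+1}^{\pm 1}$.
So $a = 0$. For $j = n-1$ there are no $x_i$, and $(*_{n-1})$ follows.

Let $j \le n-2$ and assume $(*_{j+1})$. Choose ample classes $L^{\nu}$ with $\Theta_j L^{\nu} \to \Theta_{j+1}$,
varying so slowly that $\Theta^{\nu} L^{\nu} \to \Theta_{j+1}$. Fix ample $x_1, \dots, x_{n-2-j}$ with product $\mathbf{x}$,
and put $\Sigma^{\nu} := \Theta^{\nu} \mathbf{x}$. Then $h(\Sigma^{\nu} L^{\nu}) \to 0$.

Apply (\ref{bog}) with $y = L^{\nu} + \varepsilon H$. Here $h(\Sigma^{\nu} y) \le o(1) + O(\varepsilon)$, while
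$\Sigma^{\nu} y^2 \ge 2\varepsilon \Sigma^{\nu} L^{\nu} H$ and $\Sigma^{\nu} L^{\nu} H \to \Theta_{j+1} \mathbf{x} H > 0$.
Letting $\nu \to \infty$ and then $\varepsilon \to 0$, we get $-\ch_2(E) \Theta_j \mathbf{x} \ge 0$.
If this form in the $x_i$ were non-zero, it would be a positive eigenform.
By \ref{lead} we could then complete $L_1, \dots, L_j$ to $n-2$ leading classes having non-zero product with $\ch_2(E)$.
None of their eigenvalues is $1$, which contradicts Lemma \ref{short}. So
\begin{equation}\label{ch2}
\ch_2(E) \Theta_j \mathbf{x} = 0 .
\end{equation}

Now fix an ample $y$, and let $\zeta^{\nu}$ satisfy (\ref{bog}) for $\Sigma^{\nu}$ and $y$.
By (\ref{bog}) and the Hodge index theorem, the products on $\Sigma^{\nu}$ of $\zeta^{\nu}$, $L^{\nu}$ and a basis of $N$ are bounded.
A subsequence converges to a symmetric form on $N \oplus \R \zeta \oplus \R L$ with one positive eigenvalue. For this form
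$$\zeta^2 \ge 0, \quad \zeta y \ge 0, \quad L^2 \ge 0, \quad Ly > 0, \quad
\zeta L \le \lim h(\Sigma^{\nu} L^{\nu}) = 0,$$
where the first inequality comes from (\ref{ch2}). Hence $\zeta = aL$ modulo the kernel, for some $a \ge 0$. Therefore
$$\lim h(\Sigma^{\nu} y) = a\, \Theta_{j+1} \mathbf{x} y, \qquad
\lim h(\Sigma^{\nu} y') \ge a\, \Theta_{j+1} \mathbf{x} y' \quad \text{for all ample } y' .$$
Exchanging $y$ and $y'$ shows that $a$ does not depend on $y$. By symmetry it does not depend on the $x_i$ either.
This proves $(*_j)$. Claim \ref{van} is $(*_0)$ together with (\ref{ch2}) for $j = 0$.

An invariant effective divisor $D \ne 0$ would give $h_{\OO(D)} > 0$. So hypothesis (a) of Theorem \ref{ThB} holds.

\medskip
{\it Step 3: restriction to a divisor.}
Put $E_e := \Fr^{e*}\cT_U$, and let $D \subset U$ be a smooth hyperplane section of $Y$.
Suppose that some $E_e|_D$ has a torsion-free quotient of negative degree.
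Pulling back by Frobenius, we get quotients $Q_e$ of $E_e|_D$ with $\deg Q_e \to -\infty$.
Let $E_e' := \ker(E_e \to Q_e)$. By Claim \ref{van} and Riemann--Roch, $\ch_2(E_e')H^{n-2} \ge -\deg Q_e$.
But $h_{E_e'}(H^{n-1})$ is bounded, since $E_e(-D) \subset E_e' \subset E_e$ and $E_e$ is strongly semistable of degree $0$.
This contradicts (\ref{bog}).

So all $E_e|_D$ are semistable. By Claim \ref{van} for $\cT_U$ and $\det \cT_U$, their classes $c_1$, $c_1^2$ and $\ch_2$ have degree $0$.
Such bundles form a bounded family \cite[Theorem 4.4]{La}.
They are all defined over one finite field, so there are only finitely many isomorphism classes among them.
Say $E_a|_D \cong E_b|_D$ with $a < b$.

\medskip
{\it Step 4: return to $U$.}
As $\dim D \ge 2$, this finiteness gives $j_0$ with $H^1(D, E_e^{\vee} \otimes E_{e'}(-jD)) = 0$ for all $j \ge j_0$ and all $e, e'$.
If $p^r \ge j_0$, then $\Fr^r$ on the thickening $j_0 D$ factors through $D$. So $E_{a+r} \cong E_{b+r}$ on $j_0 D$, and hence on every $jD$.

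For a reflexive sheaf $\mathcal{R}$ on $Y$ we have $H^1(Y, \mathcal{R}(-jD)) = 0$ for $j \gg 0$ \cite[XII, 1.4]{SGA2}.
So the isomorphism extends to a map on $U$. Its determinant has no zero on the ample divisor $D$, hence none on $U$.
Thus $E_{a+r}$ is isomorphic to one of its own Frobenius pullbacks.
Such a bundle is trivial on a finite \'etale cover \cite[Satz 1.4]{LS}. This is hypothesis (b).
\end{proof}

\begin{corollary}\label{per}
Assume Hyp(NR), with $X$ normal and $k$ arbitrary. Then $Z$ is the union of all positive-dimensional periodic proper subvarieties.
If $X$ is an abelian variety, then $Z = \emptyset$.
\end{corollary}

\begin{proof}
Let $W$ be such a subvariety; we may assume that it is invariant. Spread out $X, W, H, f$ and specialize to $\Fp$.
Intersection numbers, and so the multipliers, are unchanged.
By Proposition \ref{flat}, the components of the specialization of $W$ lie in the set $Z$ of the special fibre.
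So $H_m \cdot H^{\dim W - 1} \cdot W$ grows polynomially in $|m|$. Hence $V$ is trivial on $W$, and $W \subseteq Z$.
On an abelian variety every curve has a translate not contained in $Z$, so $A$ is positive on all curves.
\end{proof}

\section{Proofs of Theorem \ref{ThB} and Main Theorem \ref{Main}}

{\it We begin with Theorem \ref{ThB}.} By (a), every invariant proper closed subset of $Y$ is finite, and so is $Y \setminus U$.

\begin{setup}\label{P} {\bf The perfected universal cover.}
Fix $x \in U(k)$ and local parameters $t = (t_1, \dots, t_n)$ at $x$. Choose $\F_q$ over which $Y, f, x, t$ are defined.
Let $\varphi$ be the $k$-linear $q$-Frobenius of $Y$; so $\varphi^* t_i = t_i^q$.
Every $k$-point is periodic, and we replace $f$ by an iterate fixing $x$.

The group $\Gamma := \pi_1(U, x)$ is topologically finitely generated, being a quotient of $\pi_1$ of a complete intersection curve in $U$.
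Let $\wU \to U$ be the pointed universal pro-\'etale cover. Lift $\varphi$ and $f$ to commuting pointed maps of $\wU$. Put
$$P := \varprojlim \big(\wU \overset{\varphi}\longleftarrow \wU \overset{\varphi}\longleftarrow \cdots \big),$$
with base point $z_0$. Then $\varphi$, $f$ and $\Gamma$ act on $P$ by automorphisms.
Let $\rho_0 : P \to U$ be the projection through the first term, and put $\rho_e := \rho_0 \circ \varphi^{-e}$ for $e \in \Z$.

A {\it level} is a pair $(m, \Gamma')$ with $m \ge 0$ and $\Gamma' \le \Gamma$ open and characteristic.
For a level, put $U' := \wU/\Gamma'$, and let $Y'$ be the normalization of $Y$ in $U'$.
Let $u : Y' \to Y$ be the natural map followed by $\varphi^m$.
The $m$-th term of the limit gives a map $P \to U'$, whose composite with $u$ is $\rho_0$. Note that $f$ acts on $Y'$.

Let $\Nil$ be the category of $k$-algebras $R = k \oplus \m_R$ in which all elements of the ideal $\m_R$ are nilpotent.
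Let $\cD_e(R)$ be the set of morphisms $P_R \to U$ which reduce to $\rho_e$ modulo $\m_R$.
Let $\cG(R)$ be the monoid of $R$-endomorphisms of $P_R$ which reduce to the identity. It acts on $\cD_e(R)$ by composition on the right.
\end{setup}

\begin{lemma}\label{def}
We have $H^0(P, \OO) = k$ and $H^1(P, \OO) = 0$. For each $z \in P(k)$, evaluation at $z$ identifies
$\cD_e$ with the formal completion of $U$ at $\rho_e(z)$.
\end{lemma}

\begin{proof}
At each level, $Y' \setminus U'$ is finite, so $H^0(U', \OO) = k$.
As $n \ge 3$, local duality shows that $H^2_y(\OO_{Y'})$ has finite length for $y \notin U'$.
So $H^1(U', \OO)$ has finite dimension. It is spanned by classes killed by a power of Frobenius, and by classes fixed by Frobenius.
The latter come from $\Z/p$-covers. Both kinds vanish on $P$.

By (b), $\rho_e^* \cT_U$ is trivial. So across a small extension of Artin rings there is no obstruction,
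and the lifts form a torsor under $H^0(P, \rho_e^*\cT_U) = \cT_{U, \rho_e(z)}$.
This proves the last assertion for Artin $R$. The general case is a direct limit.
\end{proof}

Using $z_0$ and $t$, we identify $\cD_e(R)$ with the set of $n$-tuples in $\m_R$.
Deformations lift uniquely along $\wU \to U$. So $a \mapsto (\rho_e \circ a)_e$ gives
$$\cG(R) = \varprojlim \cD_e(R) = \{(s_e)_{e \in \Z} \mid s_e \in (\m_R)^{\oplus n}, \ s_{e+1}^q = s_e\}.$$
The maps $\varphi$, $f$ and $\Gamma$ act on $\cG$ by conjugation; $\varphi$ raises all coordinates to the $q$-th power.
Let $K_e := \{s_e = 0\}$ be the stabilizer of $\rho_e$. Then
$$K_{e+1} = \varphi(K_e) \subset K_e, \qquad \textstyle\bigcap K_e = 1, \qquad \bigcup K_e = \cG .$$
Each $K_e$ is stable under $f$ and $\Gamma$, and is represented by $k[t^{1/p^{\infty}}]/(t) \in \Nil$.

\begin{lemma}\label{group}
\begin{itemize}
\item[(1)] $\cG(R)$ is a group. Each $K_e$ is a pro-infinitesimal group scheme. It and its action on $\cD_e$ are defined over $\F_q$, with Frobenius $\varphi$.
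\item[(2)] For each level, sections of a bundle pulled back from $U$ descend from $P$ to $U'$ if they are fixed by $K_m$ and $\Gamma'$.
The same holds for morphisms $P_R \to U$ with $R$ Artin.
\item[(3)] Each function on $K_e$ is fixed by an open subgroup of $\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) An element $a \in \cG(R)$ acts on $\cD_e$, over $R$, by power series in $R[[t]]$ congruent to $t$ modulo $\m_R$.
Their constant terms are nilpotent and their Jacobian is a unit, so the action is bijective.
Hence right multiplication by $a$ on $\cG(R)$ is bijective, and $\cG(R)$ is a group.
The group law and the action commute with $\varphi$, so their coefficients lie in $\F_q$.

(2) Let $Q \subset \cD_{m+j}$ be the fibre of $\cD_{m+j} \to \cD_m$ over $\rho_m$.
The universal deformation gives a map $P \times Q \to P \times_{\rho_m, U, \varphi^j} U$ of finite flat $P$-schemes of degree $q^{nj}$.
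By Lemma \ref{def} it is an isomorphism over every closed point of $P$, hence an isomorphism.
In the limit over $j$, the faithfully flat $m$-th projection $P \to \wU$ is a $K_m$-torsor. Now use flat and Galois descent.

(3) For the universal element $a$ of $K_e$, the map $\rho_j \circ a$ factors through some level $(m, \Gamma')$.
For $\gamma \in \Gamma'$ we get $s_j(\gamma^{-1} a \gamma) = s_j(a)$. The coordinates $s_j$ generate $\OO(K_e)$.
\end{proof}

Let $J \subseteq K_0$ be the kernel of the action of $\cG$ on $\cD_0$. It is the largest subgroup of $K_0$ that is normal in $\cG$.
It is closed, defined over $\F_q$, and stable under $f$ and $\Gamma$. Also $\varphi(J) \subseteq J$.
Put $\cH_j := \varphi^{-j}(J)/J$ and $\cH := \bigcup_{j \ge 0} \cH_j$. The map $a \mapsto \rho_0 \circ a$ induces
$$o : \cH \to \cD_0 ,$$
which is equivariant for $K_0$ and $\Gamma$.
The proof of the next lemma follows that of \cite[Propositions 3.1 and 4.1]{GW}.

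\begin{lemma}\label{core}
$\cH$ is a formal Lie group of positive dimension, and $o$ is finite.
\end{lemma}

\begin{proof}
Let $J_j$ be the kernel of the action of $K_{-j}$ on its orbit $\{s^{q^j} = 0\} \subset \cD_0$.
It is the largest subgroup of $K_0$ normalized by $K_{-j}$. As the orbit is finite, $J_j$ contains some $K_m$. Moreover $J = \bigcap J_j$.

Suppose $J \subseteq K_1$. As $K_1$ is cut out in $K_0$ by finitely many equations, $J_j \subseteq K_1$ for some $j$.
But $\varphi(J_j)$ is the largest subgroup of $K_1$ normalized by $K_{1-j}$, so $J_j \subseteq \varphi(J_j)$.
Iterating, $J_j \subseteq \bigcap K_e = 1$, a contradiction. Hence $J \ne 1$, and so $J \ne \varphi(J)$.

For a closed subgroup $S \subseteq K_0$, let $l_m(S) := [S : S \cap K_m]$ be the length of the orbit of $\rho_m$.
It increases with $S$, it is at most $q^{nm}$, and $l_m(\varphi(S)) = l_{m-1}(S)$.
Let $S \supseteq \varphi(J)$ be a normal subgroup of $J$ of finite index $r$. For $m \gg 0$ we have $J \cap K_m \subseteq S$, whence
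$$l_m(J) = r\, l_m(S) \ge r\, l_m(\varphi(J)) = r\, l_{m-1}(J).$$
So $r \le q^n$. Thus $J/\varphi(J)$ is finite, and so is every $\cH_j$.

Now $\cH_j$ is the kernel of the Frobenius power $\varphi^j$ on $\cH$, and $\varphi : \cH_{j+1} \to \cH_j$ is surjective.
So $\OO(\cH)$ is a complete noetherian local ring on which Frobenius is injective. A reduced formal group is smooth, and $\cH_1 \ne 1$.

Finally take $m$ with $J \cap K_m \subseteq \varphi(J)$. If $a \in \varphi^{-j}(J) \cap K_0$ and $j \ge m$, then $\varphi^j(a) \in \varphi(J)$.
So the fibre of $o$ over $\rho_0$ lies in $\cH_m$, and $o$ is finite.
\end{proof}

\begin{setup}\label{comp} {\bf Companions.}
A {\it coefficient object} on a smooth variety over $\F_q$ is a lisse $\overline{\Q}_{\ell}$-sheaf for $\ell \ne p$,
or an overconvergent $F$-isocrystal over $\overline{\Q}_p$ for $\ell = p$.
Let $\mathcal{E}$ be an irreducible one, with determinant of finite order. We need two facts \cite[Theorem 0.1.1]{Ke2}.

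(C1) The characteristic polynomials of Frobenius at closed points have coefficients in one number field $E$.
Their roots have absolute value $1$ at all places not above $p$.

(C2) For every prime $\ell$, including $p$, and every $E \hookrightarrow \overline{\Q}_{\ell}$, there is an irreducible $\ell$-adic
coefficient object with the same polynomials. It is called a {\it companion}.

These facts are due to L.~Lafforgue, Abe, Deligne, Drinfeld, Abe--Esnault and Kedlaya. All but (C2) for $\ell = p$ are in \cite{Ke1},
as is the fact that the polynomials determine a coefficient object up to semisimplification.
We also use the following facts on convergent $F$-isocrystals, which are overconvergent if the variety is proper \cite{KeN}.
\begin{itemize}
\item Unit-root ones correspond to continuous $p$-adic representations of $\pi_1$ (Katz, Crew).
\item The locus where the Newton polygon is not generic is closed. It is empty or of pure codimension one \cite[Theorem 4.1]{dJO}.
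\item If this locus is empty, there is a slope filtration.
\end{itemize}
\end{setup}

\begin{lemma}\label{mono}
Let $\mathcal{V} \ne 0$ be a continuous finite-dimensional $\Q_p$-representation of the fundamental group of $U$ over a finite field.
Suppose $f^*\mathcal{V} \cong \mathcal{V}$ as $\Gamma$-modules. Then an open subgroup of $\Gamma$ fixes a non-zero vector of $\mathcal{V}$.
\end{lemma}

\begin{proof}
We may enlarge the finite field and iterate $f$. Then some subrepresentation $\mathcal{W} \subseteq \mathcal{V} \otimes \overline{\Q}_p$
is irreducible under $\Gamma$, with $f^*\mathcal{W} \cong \mathcal{W}$ as $\Gamma$-modules.
(Take a Frobenius eigenvector in the multiplicity space of a constituent of the socle.)
We show that $\Gamma$ acts on $\mathcal{W}$ through a finite group.

By class field theory on a complete intersection curve, $\det \mathcal{W}$ has finite order on $\Gamma$.
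After a constant twist it has finite order. Then $f^*\mathcal{W}$ and $\mathcal{W}$ differ by a character of finite order.
So the Frobenius eigenvalues at closed points $y$ and $f(y)$ agree up to roots of unity.

Let $D \subset U$ be a smooth hypersurface section of $Y$. By \cite[XII, 3.5]{SGA2} and purity, $\pi_1(D) \cong \pi_1(U)$.
As $D$ is proper, $\mathcal{W}|_D$ is an irreducible coefficient object. Take an $\ell$-adic companion with $\ell \ne p$, and extend it to a lisse sheaf $\mathcal{L}$ on $U$.

Any point $y \in U \setminus D$ lies, over a larger finite field, on another such section $D'$ transversal to $D$. This gives a sheaf $\mathcal{L}'$ on $U$ in the same way.
The fundamental group of $D \cap D'$ surjects onto that of $U$, and the two sheaves have the same polynomials on $D \cap D'$.
So $\mathcal{L} \cong \mathcal{L}'$ over the larger field.
Hence the eigenvalues of $\mathcal{L}$ and $\mathcal{W}$ agree, up to roots of unity, at all closed points of $U$.

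Fix any $E \hookrightarrow \overline{\Q}_p$, and let $\mathcal{E}$ be the corresponding companion of $\mathcal{L}$ on $U$.
Its Newton polygon is $f$-invariant, so it is constant by (a).
As $\mathcal{E}|_D$ is irreducible and $D$ is proper, there is only one slope. It is $0$, because the determinant has finite order.

Together with (C1), this shows that the Frobenius eigenvalues of $\mathcal{W}|_D$ have absolute value $1$ at all places.
They are thus roots of unity, of bounded degree. By Chebotarev's theorem, the trace of $\mathcal{W}$ takes finitely many values.
An irreducible linear group with finitely many traces is finite, by Burnside's theorem.
\end{proof}

\begin{proposition}\label{fixed}
For some level $(m, \Gamma')$, the formal subscheme of $\cH$ fixed by $K_m$ and $\Gamma'$ is not finite.
\end{proposition}

\begin{proof}
Suppose that all these subschemes are finite. Then a pointed map from a formal Lie group into one of them is constant.
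By Lemma \ref{group}\,(3), each $\cH_j$ is fixed pointwise at some level.

\medskip
{\it Step 1: $\cH$ is commutative.}
As $\OO(\cH)$ is noetherian, the centre of $\cH$ is the centralizer of some $\cH_j$.
Take a level fixing $\cH_j$, and let $w$ be a point of $K_m$ or an element of $\Gamma'$.
For a point $a$ of $\cH$, the points $a$ and $w(a)$ induce the same automorphism of the normal subgroup $\cH_j$.
So they differ by a central element. Hence $w$ fixes all commutators, and the commutator map $\cH \times \cH \to \cH$ is constant.

\medskip
{\it Step 2: $\cH$ is $p$-divisible.}
We have $J = \varprojlim J/\varphi^j(J) \cong \varprojlim_{\varphi} \cH_j$, so $J$ is commutative.
Suppose that $\cH[p]$ is not finite. Then $\cH[p]_{\mathrm{red}}$ is a non-trivial formal Lie group, on which $\varphi$ is surjective.
Hence $I := J[p] \ne 1$. Put $I_e := \varphi^{-e}(I)$ and $\mathcal{I} := \bigcup I_e$.
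These groups are normalized by $\cG$, $\Gamma$ and $f$. The subgroups $I_e/I$ of $\cH$ are finite, of unbounded order.
As $p$ kills $I_e$ and Frobenius is injective on it, its Verschiebung is zero. So $I_e$ is unipotent.

Let $L$ be a very ample line bundle on $Y$. By Lemma \ref{def}, each $a \in \mathcal{I}(R)$ lifts to an automorphism $\theta$ of
$(\rho_0^*L)_R$, unique up to $R^{\times}$. Here $\theta^p \in R^{\times}$, and commutators of lifts are scalars killed by $p$.
So $\theta \mapsto \theta^{2p}$ is a homomorphism. Therefore
$$a \mapsto \theta^{\otimes 2p}/\theta^{2p}$$
is a well-defined action of $\mathcal{I}$ on $M := \rho_0^*L^{\otimes 2p}$.
Being canonical, it is compatible with the natural actions of $K_0$ and $\Gamma$ on $M$. On $I \subseteq K_0$ it is the natural action.

Take a level fixing $\cH_1$, and a section $\sigma \ne 0$ of $L^{\otimes 2p}$ on $Y$.
Let $S_e \subset H^0(P, M)$ be the $I_e$-module generated by $\sigma$. It is a quotient of $\OO(I_e/I)^{\vee}$, equivariantly for $K_m$ and $\Gamma'$.
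These two groups act trivially on the cotangent space of $I_e/I$. So they act trivially on the graded pieces of a filtration of $S_e$.

The space of $I_e$-invariants in $S_e$ is non-zero, and stable under $K_m$ and $\Gamma'$.
Its lowest non-zero piece for the filtration is fixed by them.
By Lemma \ref{group}\,(2), the finite-dimensional space $H^0(Y', u^*L^{\otimes 2p})$ thus contains non-zero $I_e$-invariants for every $e$.
So it contains a section $\tau \ne 0$ invariant under all of $\mathcal{I}$.

As $u^*L$ is ample, $\tau$ vanishes at some $z \in P(k)$. Let $B \subseteq U$ be the scheme-theoretic closure of the points $\rho_0(a(z))$,
for all $R$ and all $a \in \mathcal{I}(R)$. It lies in the image of the divisor of $\tau$, so $B \ne U$.
It is not finite, by Lemmas \ref{def} and \ref{core}.
Some iterate of $f$ fixes $\rho_0(z)$, hence maps $z$ into $\Gamma z$, hence preserves $B$. This contradicts (a).

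\medskip
{\it Step 3: conclusion.}
Let $\cB \subseteq \cH$ be the isoclinic $p$-divisible subgroup on which the eigenvalues of $\varphi$ have the largest $p$-adic valuation $v$.
It is stable under $\Gamma$ and $f$. We check the known fact that such a subgroup is rigid, so that $K_0$ fixes it.

For $w \in K_0(R)$, the homomorphism $\delta := w - \mathrm{id} : \cB_R \to \cH_R$ vanishes modulo $\m_R$.
By the Dieudonn\'e--Manin classification, there is $r$ such that for all $e \ge 0$
$$\alpha_e := p^{r + \lfloor ve \rfloor} \varphi^{-e} \in \End(\cH), \qquad
\beta_e := p^{r - \lfloor ve \rfloor} \varphi^{e} \in \End(\cB).$$
Let $\delta^{(e)}$ be the base change of $\delta$ by the $q^e$-th power map of $R$.
From $\varphi^e \delta = \delta^{(e)} \varphi^e$ we get $p^{2r} \delta = \alpha_e \delta^{(e)} \beta_e$.
For given $j$ and $e \gg 0$, the map $\delta^{(e)}$ kills $\cB[p^j]$, as only finitely many nilpotent coefficients are involved.
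So $p^{2r}\delta = 0$, and $\delta = 0$.

Let $\Gamma$ act on $\mathcal{V} := \End(\cB) \otimes \Q$ by left multiplication. The action is continuous by Lemma \ref{group}\,(3).
As $\cB$ is isoclinic, $p^{-a}\varphi^b$ is an automorphism of $\cB$ for some $a, b > 0$.
It extends the action to the fundamental group of $U$ over $\F_{q^b}$.
The action of $f$ on $\cB$ gives $f^*\mathcal{V} \cong \mathcal{V}$.
By Lemma \ref{mono}, there are $\Gamma'$ and $0 \ne \beta \in \End(\cB)$ with $\gamma \beta = \beta$ for all $\gamma \in \Gamma'$.
So $\beta$ maps $\cB$ into the fixed subscheme of the level $(0, \Gamma')$, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{ThB}]
Take the level of Proposition \ref{fixed}, and let $x' \in U'$ be the base point.
By Lemma \ref{group}\,(2), the map $o$ sends fixed points with values in Artin rings to deformations of $u|_{U'}$.
These extend to $Y'$ by normality. As $o$ is finite, $u$ is not an isolated point of the scheme $\Hom(Y', Y)$.

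Let $\mathcal{M}$ be a reduced component through $u$; it has positive dimension. As conjugation by $f$ fixes $u$, an iterate of $f$ preserves $\mathcal{M}$.
Evaluation at $x'$ is an equivariant map $\mathcal{M} \to Y$. It is unramified at $u$, because sections of $u^*\cT_U$ are constant on $P$.
By (a) it is dominant, and the largest open set over which it is finite has finite complement.
So there is a smooth complete curve $C \to \mathcal{M}$ on which evaluation is not constant.

Suppose that the Albanese variety $T$ of $Y'$ is zero. By the see-saw principle, the pullback of an ample bundle under $Y' \times C \to Y$
is an exterior product of ample bundles. This is impossible, as $\dim (Y' \times C) > \dim Y$. So $T \ne 0$.
The Albanese map $a : Y' \to T$ is $f$-equivariant, and all points of $T(k)$ are periodic. So $a$ is finite, by (a).

The last argument is due to Serre. The differential $\cT_{U'} \to \Lie T \otimes \OO$ is a constant matrix on $P$.
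Its image is thus $\mathfrak{h} \otimes \OO$ for a subspace $\mathfrak{h}$.
If a local vector field maps to $\xi \in \mathfrak{h}$, its $p$-th power maps to $\xi^p$. So $\mathfrak{h}$ defines a subgroup of $T$ of height one.
The map $Y' \to T/\mathfrak{h}$ has zero differential, hence factors through the relative Frobenius of $Y'$.
So the Albanese map of $Y'^{(p)}$ factors through the isogeny $T/\mathfrak{h} \to T^{(p)}$.
By the universal property this isogeny is an isomorphism, and $\mathfrak{h} = \Lie T$.

Thus the finite map $a$ is \'etale on $U'$, and everywhere by purity. By the Serre--Lang theorem, $Y'$ is an abelian variety.
The Galois cover $Y' \to Y$ with group $\Gamma/\Gamma'$ is the one required.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{Main}]
We first prove:
\begin{itemize}
\item[$(\dagger)$] There are an abelian variety $T$, a finite group $F$ acting on it, and a birational morphism $c : X \to T/F$ with $f$-periodic
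exceptional locus. Over the complement of a finite set, $c$ is an isomorphism and $F$ acts freely.
\end{itemize}
By spreading out and specializing, the truth of $(\dagger)$ is not affected by an extension of algebraically closed fields.

\medskip
{\it Step 1: reduction.}
Spread out $X$, $f$ and a very ample $H$ over a domain smooth over $\Z$ or $\F_p$, as a flat family with geometrically normal and integral fibres.
Embed this domain in $O = W(\Fp)$ or $\Fp[[s]]$, by sending \'etale coordinates to algebraically independent elements.
We get a flat projective $O$-scheme $\mathfrak{X}$ with an automorphism $f$, and may assume that $X$ is its geometric generic fibre.

The special fibre $X_0$ satisfies Hyp(NR). By Proposition \ref{flat} and Theorem \ref{ThB}, there is an \'etale map $T_0^{\circ} \to X_0$,
where $i : T_0^{\circ} \hookrightarrow T_0$ is the complement of a finite set in an abelian variety.
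It is equivariant for an iterate $g$ of $f$, which acts on $T_0$.

\medskip
{\it Step 2: lifting.}
This map and $g$ lift uniquely to \'etale maps $T_{\nu}^{\circ} \to X_{\nu}$ over the infinitesimal neighbourhoods $X_{\nu}$ of $X_0$.
As $T_0$ is smooth of dimension $\ge 3$, we have $i_*\OO = \OO$ and $R^1i_*\OO = 0$.
By induction on $\nu$, the sheaves $i_*\OO_{T_{\nu}^{\circ}}$ define a flat formal lifting of $T_0$ with an action of $g$.

The pullback of $H$ to $T_0^{\circ}$ extends to a big, hence ample, line bundle on $T_0$.
By the same vanishing, the direct images of the pullbacks of $H$ to the $T_{\nu}^{\circ}$ are line bundles lifting it.
By Grothendieck's existence theorem, we get a smooth projective $O$-scheme $\mathfrak{T}$ with an automorphism $g$.
Its geometric generic fibre $T_1$ is an abelian variety \cite[Theorem 6.14]{GIT}.

The pullbacks of the sections of $H$ algebraize too. They define an equivariant rational map $\mathfrak{T} \dashrightarrow \mathfrak{X}$,
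which is \'etale along $T_0^{\circ}$. So we have a generically \'etale equivariant map $\psi : T_1 \dashrightarrow X$.
By specialization, $T_1$ has no positive-dimensional periodic proper subvariety.

\medskip
{\it Step 3: proof of $(\dagger)$.}
Restrict $\psi$ to its domain of definition, and let $X^{\circ}$ be the largest open set over which it is finite \'etale.
Then $X^{\circ}$ is non-empty and $g$-invariant, so its preimage has finite complement in $T_1$.
By purity and the Serre--Lang theorem, the Galois closure of this cover of $X^{\circ}$ is the complement of a finite set in an abelian variety $T$.
The Galois group $F$ acts on $T$, and $X^{\circ}$ is an open subset of $Y := T/F$ with finite complement.

On the closure of the graph of $X \dashrightarrow Y$, the complement of $X^{\circ}$ maps into the finite set $Y \setminus X^{\circ}$.
So this closure is finite and birational over the normal variety $X$. Hence $c : X \to Y$ is a morphism, and $(\dagger)$ holds.

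\medskip
{\it Step 4: the group $G$.}
We return to the given field $k$. Dividing $T$ by the translations in $F$, we may assume that $F$ acts faithfully on $\pi_1(T)$.
By purity, $T \to Y$ is \'etale over the smooth locus $U$, and $\pi_1(U)$ is an extension of $F$ by the abelian group $\pi_1(T)$.
The latter is the set of elements with open centralizer, so it is characteristic.
Hence every automorphism of $Y$ lifts to a birational self-map of $T$, which is an automorphism.
Also, $F$ acts on $H^0(T, K_T)$ by a character, so $|F|K_Y \sim 0$.

An iterate of $f$ descends to $Y$ and lifts to $T$. By Remark \ref{conv} and Corollary \ref{per},
neither $T$ nor $Y$ has a positive-dimensional periodic proper subvariety.
So the exceptional locus of $c$ is $Z$, and $c$ contracts exactly the curves on which $V$ vanishes.

As $G$ preserves $V$, it preserves this set of curves. So it descends to $Y$.
Let $\widetilde{G}$ be the group of all lifts to $T$. This proves (1) and (2).
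Finally, the components of $Z$ are $G$-periodic, and $G$-periodic subvarieties are $f$-periodic. So (3) follows from Corollary \ref{per}.
\end{proof}

\end{document}
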